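\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\UST}{\mathcal{T}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\ec}{ec}
\DeclareMathOperator{\Var}{Var}

\title{\bfseries One Long Excursion:\\ Random Eulerian Cycles of the Two-Dimensional Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We settle the two-dimensional case of Aldous's problem on the excursions of a
uniformly random Eulerian cycle of the bidirected torus. On the $N\times N$
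torus, one of the four excursions from the origin contains all but a tight
number of the $4N^2$ arcs. The other three have total length above $t$ with
probability at most $C\exp(-c\sqrt{\log t/\log\log t})$, uniformly in $N$.
We identify their limit law and show that the square root of their limiting
total length has infinite mean. The proof describes a traversal by one reserved
arc and one iterator per vertex. It also shows that the rotor walk on $\Z^2$
started from the uniform spanning tree is almost surely recurrent, for every
rotor mechanism.
\end{abstract}

\section{Introduction.}

The \emph{bidirected torus} arises from the $N\times N$ grid with periodic
boundary by replacing each edge with two opposite arcs. An \emph{Eulerian cycle}
runs through each of its $4N^2$ arcs once. It therefore passes the origin four
times, and these visits cut it into four \emph{excursions}. Eulerian cycles of
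directed graphs are easy to count and to sample, but little is known about the
geometry of a typical one.

In this paper, we show that a uniformly random Eulerian cycle of the torus has
exactly one long excursion. Let $S_N$ be the total length of the three shortest
excursions. We prove that, for all $N\ge3$ and $t\ge16$,
\begin{equation}\label{eq:main}
  \Prob(S_N>t)\;\le\;\delta(t):=C\exp\Bigl(-c\sqrt{\log t/\log\log t}\Bigr).
\end{equation}
(Throughout, $c$ and $C$ are positive absolute constants that may change from
line to line.) The three short excursions converge in distribution to the first
three excursions of an explicit walk on $\Z^2$. As a consequence, the cycle
covers any fixed box within a single time window whose length is tight as
$N\to\infty$. To our knowledge, it was not previously known even that
$S_N/N^2\to0$ in probability.

\subsection{Aldous's Problem.}

Aldous asked in 1996 what a uniformly random Eulerian cycle of the bidirected
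torus $\Z_N^d$ looks like. The problem was published with Yu~\cite{AY}, with the
lengths of the excursions from the origin as the concrete question, and it heads
Aldous's 2022 selection of open problems~\cite{Aldous}. We treat $d=2$ only.

The natural comparison is with simple random walk, which in the plane is only
just recurrent: its return time exceeds $t$ with probability of order $1/\log t$.
By~\eqref{eq:main}, the short excursions of an Eulerian cycle have a tail that
is smaller than every power of $1/\log t$.

\subsection{The Standard Sampler.}

A uniform Eulerian cycle can be generated from a uniform spanning tree directed
towards a root~\cite{KMUW}. One walks from the root, always leaves along a random
unused arc, and keeps each tree arc for last. This walk is hard to analyse step
by step. It interacts with its entire past, the tree has long-range correlations,
and a small change in the choices can reroute everything that follows.

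\subsection{Our Idea.}

We start from the observation behind the space-efficient version of Hierholzer's
algorithm by Ismaili Alaoui, Plump, and Wild~\cite{IPW}. A traversal need not
remember its history, since the order in which detours are taken does not matter.
One \emph{reserved} arc and one \emph{iterator} per vertex are enough.

We use this state as a certificate. Suppose that we can assign values to the
iterators so that every vertex is entered as often as it is left, with full
iterators near the origin and empty ones far away. We call such an assignment a
\emph{fence}. A fence forces the walk back to the origin, in whatever order the
arcs are taken, and it depends only on the reserved arcs in an annulus.

To find fences, we let the iterators wrap around and walk on until we reach a
distant sink. This preserves the law of the tree. If an annulus has no fence,
however, then a certain additive statistic of the tree decreases substantially,
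apart from a rare exception. The statistic has small variance, so this cannot
happen too often. Well-separated annuli are nearly independent,
and~\eqref{eq:main} follows.

\subsection{Related Work.}

The correspondence between Eulerian cycles and trees of last exits underlies the
BEST theorem~\cite{BEST}. Work on random Eulerian cycles has mostly concerned
counting and sampling; see, e.g., Creed and Cryan~\cite{CC} and
Anari~\cite{Anari}.

A walk with cyclic iterators is known as an Eulerian walker~\cite{PDDK} or
\emph{rotor walk}. Closest to our work is that of Chan~\cite{Chan1,Chan2}, who
starts it from the wired uniform spanning forest of a \emph{transient} graph and
proves that it is transient. Bou-Rabee and Peres~\cite{BP} determine its range
exponent on $\Z^2$ for independent initial rotors. Neither setting includes the
planar spanning tree, which is the one that our problem requires.

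We borrow several tools. Lemmata~\ref{l:reverse} and~\ref{l:rounds} are versions
of known facts~\cite{HLMPPW,FLP}. Fences generalise the reflecting boundaries of
Angel and Holroyd~\cite{AH}. Our additive statistic is the weight function of
Holroyd and Propp~\cite{HP}, and Chan~\cite{Chan2} also confines a walk by means
of a component of a rooted forest.

\subsection{Outline.}

Section~\ref{s:prelim} fixes notation and states the results that we cite.
Section~\ref{s:walk} translates Eulerian cycles into walks and introduces fences.
Section~\ref{s:analysis} shows that fences exist and derives the theorems.

\section{Preliminaries.}\label{s:prelim}

We write $\|v\|$ for the maximum norm and $B_r=\{v\in\Z^2:\|v\|\le r\}$. We work
with three graphs: the plane $\Z^2$, the torus $\Z_N^2$, and the \emph{wired box}
$W_R$, obtained from $\Z^2$ by identifying all vertices outside $B_R$. The finite
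graphs have a \emph{sink} $y$. In $W_R$ it is the identified vertex, and in
$\Z_N^2$ it is $(\lfloor N/2\rfloor,0)$. Each edge stands for two opposite arcs.
The Laplacian is $Lf(v)=\sum_{w\sim v}(f(v)-f(w))$, and the energy $\En(f)$ is
the sum of $(f(v)-f(w))^2$ over all edges $vw$.

Let $\ec(H)$ be the number of Eulerian cycles of a digraph $H$, counted up to
cyclic shift and ignoring isolated vertices. We use the following known results.

\begin{description}
\item[(F1)] \emph{BEST theorem}~\cite{BEST}. If each vertex $v$ of $H$ has in- and
out-degree $d_v\ge1$, then $\ec(H)=\tau\prod_v(d_v-1)!$, where $\tau$ is the
number of spanning trees directed towards any fixed vertex.

\item[(F2)] \emph{The planar tree}~\cite{Pemantle,BLPS}. The uniform spanning
trees of $B_R$ and of $W_R$ converge to the same random spanning tree $\UST$ of
$\Z^2$. Almost surely, each vertex starts exactly one infinite path in $\UST$.
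Each edge belongs to $\UST$ with probability $1/2$. The duals of the edges
outside $\UST$ form a copy of $\UST$ on the dual lattice.

\item[(F3)] \emph{Monotonicity}~\cite[Chapters 4 and 10]{LP}. An edge belongs to
the uniform spanning tree with probability equal to the effective resistance
between its ends. Conditioning on edges being present or absent amounts to
contracting or deleting them. Identifying vertices makes the tree, as a set of
edges, stochastically smaller.

\item[(F4)] \emph{Potential kernel}~\cite[Chapter 4]{LL}. There is a function $a$
on $\Z^2$ with $La=-4\cdot\mathbf 1_0$ and
$a(v)=\frac2\pi\log|v|+\kappa+\mathrm O(|v|^{-2})$, for a constant $\kappa$.
The inverse $\Gamma$ of $L$ on $B_R$ with zero boundary values satisfies
$4\Gamma(v,z)=\E\,a(Z-v)-a(z-v)$, where $Z$ is the first vertex outside $B_R$ on
a simple random walk from $z$. Consequently, $\Gamma(0,0)\le C\log R$, and
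\begin{equation}\label{eq:grad}
  |\Gamma(v,z)-\Gamma(w,z)|\le \frac{C}{1+\|v-z\|}
  \qquad\text{for } v,w,z\in B_{R/2} \text{ with } v\sim w .
\end{equation}

\item[(F5)] \emph{Balls in the tree} (\cite[Theorem 1.1]{BM}, with the growth
estimate of~\cite{Lawler}). Let $\UST(\ell)$ be the set of vertices within
distance $\ell$ of $0$ in $\UST$. For $r,\lambda\ge1$, each of the events
$B_r\not\subseteq\UST(\lambda r^{5/4})$ and
$\UST(\lambda^{-1}r^{5/4})\not\subseteq B_r$ has probability at most
$C\lambda^{-1/5}$.
\end{description}

\section{Reserved Arcs and Iterators.}\label{s:walk}

\subsection{From Cycles to Walks.}

A \emph{mechanism} gives each vertex other than the sink a cyclic order of its
four outgoing arcs. A \emph{configuration} $F$ gives each such vertex $v$ a
\emph{reserved} outgoing arc $F(v)$. Together they define the \emph{list} of $v$,
which is the cyclic order written so that $F(v)$ comes last. We regard a spanning
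tree as a configuration by directing it towards the sink or, for $\UST$, along
its infinite paths.

\begin{definition}[Walk]
The \emph{walk} starts at $X_0=0$ with a configuration $F_0$. In each step, it
advances the reserved arc of the current vertex to the next arc in the cyclic
order, and it follows that arc. It stops if it reaches the sink. We write $X_t$
and $F_t$ for the position and the configuration after $t$ steps, and $\theta_j$
for the time of the $j$th return to $0$, with $\theta_0=0$.
\end{definition}

Thus each vertex iterates through its initial list and wraps around at the end.
We call the steps from time $\theta_{4j}$ to time $\theta_{4j+4}$ \emph{round}
$j$. A round is \emph{complete} if all four of its returns take place. If
$X_t=0$, the \emph{basin} at time $t$ is the set of vertices from which the arcs
of $F_t$ lead to $0$, including $0$ itself.

\begin{lemma}\label{l:reverse}
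Fix a mechanism on $W_R$ or $\Z_N^2$, and let $F_0$ be a spanning tree.
\begin{enumerate}
\item If $X_t=0$, then the arcs of $F_t$ other than $F_t(0)$ form a forest rooted
at $\{0,y\}$, and the basin contains every vertex visited so far.
\item The pair $(F_t,X_t)$ determines the pair $(F_0,t)$.
\item The walk reaches $y$, and the map from $F_0$ to the final configuration is
a permutation of the spanning trees.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t\ge1$, and let $e$ be the arc of the latest step. If $v$ has been left,
then $F_t(v)$ is its most recent exit. Either this arc is $e$, or its head was
left at a later time. Hence the arcs of $F_t$ lead from $v$ to $e$. As $F_0$ is
acyclic, every cycle of $F_t$ contains a vertex that has been left, and therefore
contains $e$. This proves Statement~1, which is trivial for $t=0$.

If $F_t$ has a cycle, then $e$ is the arc of that cycle which enters $X_t$.
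Otherwise, $e$ is the arc entering $X_t$ on the path from $0$ in $F_t$, and in
particular $X_t\ne0$. So we can tell from $(F_t,X_t)$ whether $t=0$, and if not,
we can undo the latest step. This proves Statement~2.

It follows that no state repeats, so the walk reaches $y$. The final
configuration is acyclic, because no cycle can contain an arc into $y$.
Statement~3 now follows from Statement~2.
\end{proof}

Let $G=\Z_N^2$. For a closed trail $\gamma$, let $|\gamma|$ be its length and put
\[
  M_N(\gamma)=\ec(G-\gamma)/\ec(G),
\]
where $G-\gamma$ is $G$ without the arcs of $\gamma$. Let $\mathcal L$ be the set
of list systems whose reserved arcs form a spanning tree. A uniform element of
$\mathcal L$ consists of a uniform spanning tree and an independent \emph{uniform
mechanism}, in which all cyclic orders are independent and uniform.

\begin{lemma}\label{l:count}
Let $\gamma$ be a closed trail in $G$ that starts at $0$ and avoids $y$.
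\begin{enumerate}
\item If $\gamma$ leaves $0$ at most three times, then the walk begins with
$\gamma$ for exactly $M_N(\gamma)|\mathcal L|$ elements of $\mathcal L$.
\item If $\gamma$ leaves $0$ four times, then the walk begins with $\gamma$ for
exactly $M_N(\gamma)|\mathcal L|$ of the list systems whose reserved arcs other
than $F(0)$ form a forest rooted at $\{0,y\}$.
\item If $\gamma$ leaves $0$ exactly three times, then a uniform Eulerian cycle
contains $\gamma$ as a consecutive block with probability $M_N(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The walk begins with $\gamma$ if and only if every list begins with the exits
that $\gamma$ takes at that vertex, in order. Deleting these exits gives a
bijection with the list systems of $G-\gamma$.

Call a vertex \emph{exhausted} if $\gamma$ uses all its outgoing arcs, and hence
all its incoming arcs. The reserved arc of any other vertex lies in $G-\gamma$,
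so its head is not exhausted. From an exhausted vertex, the reserved arcs lead
forward in time along $\gamma$ until they reach $0$ or a vertex that is not
exhausted. In both Statements~1 and~2, the condition on the reserved arcs
therefore says exactly that those of $G-\gamma$ form a tree directed towards $y$.
By (F1), there are $\ec(G-\gamma)/3!$ such list systems, while
$|\mathcal L|=\ec(G)/3!$.

In Statement~3, the origin has out-degree one in $G-\gamma$. Deleting the block
$\gamma$ is thus a bijection onto the Eulerian cycles of $G-\gamma$.
\end{proof}

\subsection{Rounds and Fences.}

\begin{lemma}\label{l:rounds}
No arc is used twice in one round. In a complete round, every vertex that belongs
to the basin at the start of the round is left exactly four times.
\end{lemma}

\begin{proof}
The first repeated arc would be the fifth exit from some $v$ in this round. Then
$v\ne0$, so $v$ has been entered through five distinct arcs, which is impossible.

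A complete round thus uses all four arcs into $0$. Suppose that it uses all arcs
into $w$, and that $vw$ is reserved at the start of the round, where $v\ne0$.
Since $vw$ comes last in its list, $v$ is left four times, and so all arcs into
$v$ are used. The claim follows by induction along the basin.
\end{proof}

Let $u$ be a finitely supported function from the vertices to the non-negative
integers. Let each vertex $v$ send one token along each of the first $u(v)$
entries of its periodically repeated initial list. We call $u$ \emph{balanced} if
every $v$ receives exactly $u(v)$ tokens. For example, the numbers of exits made
up to a return to $0$ form a balanced function.

\begin{definition}[Fence]
An \emph{$(r,r')$-fence} is a balanced function with values in $\{0,\dots,4\}$
that equals $4$ on $B_r$ and $0$ outside $B_{r'}$.
\end{definition}

A vertex with value $0$ or $4$ sends the same tokens whatever its list is. For a
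fixed mechanism, the existence of an $(r,r')$-fence therefore depends only on the
reserved arcs in $B_{r'}\setminus B_r$.

\begin{lemma}\label{l:fence}
Let $u$ be balanced and zero at the sink, if there is one.
\begin{enumerate}
\item The walk makes at least $u(0)$ returns to $0$, and up to the last of these
it leaves each vertex $v$ at most $u(v)$ times.
\item The function $\min(u,4)$ is balanced.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that, before return number $u(0)$, some vertex $v$ is the first to be left
$u(v)+1$ times. Then $v\ne0$, so $v$ has been entered $u(v)+1$ times. Each entry
corresponds to a different token sent to $v$, a contradiction. For the same
reason the walk cannot enter the sink. Statement~1 follows as $u$ has finite sum.

Under $\min(u,4)$, a vertex $v$ receives at most $u(v)$ tokens, and at most one
along each arc. So no vertex receives more than it sends. The totals agree, which
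forces equality everywhere.
\end{proof}

\section{Analysis.}\label{s:analysis}

Subsection~\ref{ss:local} shows that the reserved arcs in well-separated annuli
are nearly independent. Subsection~\ref{ss:exist} gives each annulus a fair
chance of containing a fence. Subsection~\ref{ss:lengths} returns to Eulerian
cycles.

\subsection{Locality of the Spanning Tree.}\label{ss:local}

Let $A(r,r')=\{v:r\le\|v\|\le r'\}$. A \emph{crossing} of this annulus is a path
inside it whose ends have norms $r$ and $r'$. A set of edges \emph{crosses it
twice} if it contains two edge-disjoint crossings. This is an increasing event.

\begin{lemma}\label{l:twice}
For integers $r\ge1$ and $K\ge2$, the tree $\UST$ crosses $A(r,Kr)$ twice with
probability at most $CK^{-1/16}$.
\end{lemma}

\begin{proof}
We may assume that $K$ is large. Let $J(r,r')$ be the event that the tree path
between some two vertices of $B_r$ leaves $B_{r'}$. Applying (F5) with
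$\lambda=(r'/r)^{5/8}$ gives $\Prob(J(r,r'))\le C(r/r')^{1/8}$. Put
$m=\lfloor\sqrt K\,r\rfloor$, and suppose that there are two edge-disjoint
crossings.

\paragraph{Case 1.}
\textit{The reserved arcs lead from some $x$ of norm $Kr$ to some $v\in B_m$.}
Consider the path in the dual tree between the two faces next to $F(v)$. Together
with the dual of $F(v)$, it forms a cycle that surrounds the finite component of
$\UST-F(v)$, and this component contains $x$. Hence $J(m+1,Kr-1)$ occurs for the
dual tree.

\paragraph{Case 2.}
\textit{There are no such $x$ and $v$.}
Any path in $\UST$ first follows reserved arcs and then runs against them. Read
from its inner end, each of our crossings must therefore follow reserved arcs
until it has left $B_m$. These two initial segments cannot meet in $B_m$, as they
would share the next arc. So the tree path between the two inner ends leaves
$B_m$, and $J(r,m)$ occurs.

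\medskip\noindent
By (F2) and the bound on $J$, each case has probability at most $CK^{-1/16}$.
\end{proof}

\begin{lemma}\label{l:mix}
The following statements hold.
\begin{enumerate}
\item If $R\ge4s$, then the restrictions to $B_s$ of $\UST$ and of the uniform
spanning tree of $W_R$ have total variation distance at most $Cs^2/R^2$. For
$\Z_N^2$ with $N\ge20s$, the corresponding bound is $Cs^2/N^2$.
\item Let $K\ge16$. Let the event $H$ depend on the edges of $\UST$ inside
$B_\rho$, with $\Prob(H)>0$. Let $H'$ depend on edges whose ends have norm at
least $K\rho$. Then $|\Prob(H'\mid H)-\Prob(H')|\le C/K^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If one random edge set stochastically dominates another, a monotone coupling
bounds their total variation distance by the sum of the differences of their edge
probabilities. We therefore estimate these differences.

For an edge $e=xx'$, put $f(v)=(a(v-x')-a(v-x))/4$. Then
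$Lf=\mathbf 1_x-\mathbf 1_{x'}$ and $\En(f)=1/2$. By (F4), at distance $\ell$
from $e$ the function $f$ is $\mathrm O(1/\ell)$ and its increments are
$\mathrm O(1/\ell^2)$. Suppose that we identify a vertex set on which $\psi$ is
constant, where $\psi$ or $f-\psi$ has finite support. By Dirichlet's principle,
the resistance across $e$ remains at least
\[
  2(\psi(x)-\psi(x'))-\En(\psi)=\tfrac12-\En(f-\psi).
\]
Let $\chi_r$ equal $1$ on $B_r$ and $0$ outside $B_{2r}$, interpolated linearly
in the norm.

For Statement~1, take $\psi=\chi_{R/2}f$. This shows that each edge inside $B_s$
has probability at least $1/2-C/R^2$ in $W_R$. By (F3), $\UST$ dominates the tree
of $W_R$, so the first bound follows by summing over the edges. The tree of
$\Z_N^2$ dominates that of $W_{\lfloor N/3\rfloor}$, and its edge probabilities
are $(N^2-1)/(2N^2)<1/2$. This gives the second bound.

For Statement~2, let $e$ be at distance $\ell\ge K\rho$ from $0$, and take
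$\psi=f-\chi_\rho\cdot(f-f(0))$. Let $\nu$ be the law of the tree after
identifying $B_\rho$. We obtain that $e$ has probability at least
$1/2-C\rho^2/\ell^4$ under $\nu$. By (F3), $\Prob(\cdot\mid H)$ dominates $\nu$
on the edges that are not inside $B_\rho$. The same argument for the dual tree
gives $\Prob(e\in\UST\mid H)\le1/2+C\rho^2/\ell^4$. Summing over $e$ yields
$|\Prob(H'\mid H)-\nu(H')|\le C/K^2$. This also holds when $H$ is the sure event,
and the claim follows.
\end{proof}

Lemma~\ref{l:mix} concerns undirected edges, so we need to recover the directions
locally.

\begin{lemma}\label{l:orient}
Let $p<p'<q<q'$. Consider a spanning tree directed towards infinity or towards a
sink outside $B_{q'}$. If it crosses neither $A(p,p')$ nor $A(q,q')$ twice, then
for each $v\in B_q\setminus B_{p'}$, the arc $F(v)$ is the only arc at $v$ that
begins a tree path inside $A(p,q')$ to a vertex of norm $q'$.
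\end{lemma}

\begin{proof}
The directed path from $v$ reaches norm $q'$. It avoids $B_p$, for otherwise it
would cross $A(p,p')$ twice. If another arc at $v$ began such a path, the two
paths would be edge-disjoint, and each would contain a crossing of $A(q,q')$.
\end{proof}

\begin{remark}\label{r:local}
By the same argument, the edges inside $B_{q'}$ determine all reserved arcs in
$B_q$ unless $A(q,q')$ is crossed twice. By Lemmata~\ref{l:twice}
and~\ref{l:mix}, the directed tree of $\Z_N^2$ thus converges in distribution to
the directed tree $\UST$ on every fixed box.
\end{remark}

\subsection{Existence of Fences.}\label{ss:exist}

Fix an arbitrary mechanism; no constant will depend on it. Let $\rho\ge1$ and $K$
be integers, with $K$ larger than a suitable absolute constant. Put $r_i=K^i\rho$
and $R=r_6$. In the next three lemmata, we run the walk on $W_R$ from a uniform
spanning tree $F_0$. We write $F'$ for the final configuration and $U(v)$ for the
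total number of exits from $v$.

Let $h$ be the voltage of the unit current from $B_{r_2}$ to
$\{v:\|v\|\ge r_3\}$, with $h=0$ on the latter set. Then $Lh=\eta_2-\eta_3$,
where $\eta_i$ is a probability measure on the vertices of norm $r_i$. The number
$g=h(0)=\En(h)$ is the effective resistance between the two sets. There are
$8k+4$ edges between norms $k$ and $k+1$, so the Nash-Williams inequality gives
$g\ge c\log K$. In particular, we may assume $g\ge8$. Define
\[
  D=\tfrac14\sum_vU(v)\bigl(\eta_2(v)-\eta_3(v)\bigr).
\]

We now define the additive statistic. At each $v\ne y$, choose a function
$\varphi_v$ on the outgoing arcs that vanishes on one of them and that increases
by
\[
  h(w)-h(v)+\tfrac14Lh(v)
\]
when the cyclic order advances to the arc $vw$. This is possible because the four
increments sum to zero. Put $\Phi(F)=\sum_v\varphi_v(F(v))$. Summing over all
steps of the walk gives
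\begin{equation}\label{eq:phi}
  \Phi(F')-\Phi(F_0)=D-g.
\end{equation}

\begin{lemma}\label{l:var}
We have $\Var\Phi(F_0)\le Cg\log R$.
\end{lemma}

\begin{proof}
Give each arc $vw$ a weight $x_{vw}$. By the matrix-tree theorem, the total
weight of the trees directed towards $y$ is the determinant of
$\sum_{vw}x_{vw}\mathbf 1_v(\mathbf 1_v-\mathbf 1_w)^{\mathsf T}$, where
$\mathbf 1_y=0$. Differentiate its logarithm twice at $x\equiv1$. For $v\ne z$,
this shows that the indicators of $F_0(v)=vw$ and $F_0(z)=zw'$ have covariance
\[
  -\bigl(\Gamma(v,z)-\Gamma(w,z)\bigr)\bigl(\Gamma(z,v)-\Gamma(w',v)\bigr).
\]
Let $b(v)=\sum_{w\sim v}(h(w)-h(v))^2$. Then $|\varphi_v|\le C\sqrt{b(v)}$ and
$\sum_vb(v)=2g$, and $b$ vanishes outside $B_{r_3}$. By~\eqref{eq:grad} and the
inequality $2\sqrt{b(v)b(z)}\le b(v)+b(z)$,
\[
  \Var\Phi(F_0)
  \le C\sum_{v,z\in B_{r_3}}\frac{\sqrt{b(v)b(z)}}{(1+\|v-z\|)^2}
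  \le C\log R\sum_vb(v).\qedhere
\]
\end{proof}

\begin{lemma}\label{l:drop}
We have $\Prob(D>g/2)\ge c\sqrt{\log K/\log R}$.
\end{lemma}

\begin{proof}
Let $\varepsilon=\Prob(D>g/2)$. By~\eqref{eq:phi}, for every real $x$,
\[
  \Prob\bigl(\Phi(F_0)\le x\bigr)
  \le\varepsilon+\Prob\bigl(\Phi(F')\le x-g/2\bigr).
\]
By Lemma~\ref{l:reverse}, $F'$ has the same law as $F_0$. Hence $\Phi(F_0)$ lies
in any given interval $(x-g/2,x]$ with probability at most $\varepsilon$.

Let $\sigma^2=\Var\Phi(F_0)$. By Chebyshev's inequality, some closed interval of
length $4\sigma$ has probability at least $3/4$. Therefore
$\varepsilon\,(8\sigma/g+1)\ge3/4$. Lemma~\ref{l:var} gives
$\sigma/g\le C\sqrt{\log R/\log K}$, and the claim follows since $K\le R$.
\end{proof}

\begin{lemma}\label{l:one}
The tree $F_0$ has an $(r_1,r_4)$-fence with probability at least
\[
  c\sqrt{\log K/\log R}-CK^{-1/16}\log R .
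\]
\end{lemma}

\begin{proof}
Call a visit to $0$ \emph{regular} if its basin $T$ satisfies
\[
  T\supseteq B_{r_i}\quad\text{or}\quad T\subseteq B_{r_{i+1}-1}
  \qquad\text{for each } i\in\{1,3\}.
\]
We first show that irregular visits are rare. At such a visit, both trees of the
forest from Lemma~\ref{l:reverse} cross $A(r_i,r_{i+1})$, for $i=1$ or for $i=3$.
If $W_R$ has $\tau$ spanning trees, then it has $\Gamma(0,0)\tau\le C\tau\log R$
forests rooted at $\{0,y\}$. These forests are the spanning trees of $W_R$ with
$0$ and $y$ identified. By (F3) and Lemma~\ref{l:twice}, at most a fraction
$CK^{-1/16}$ of them cross one of the two annuli twice. Each forest extends to
four configurations, and by Lemma~\ref{l:reverse} each configuration occurs at a
visit to $0$ for at most one pair $(F_0,t)$. So an irregular visit occurs with
probability at most $CK^{-1/16}\log R$.

By Lemma~\ref{l:drop}, it remains to find a fence when $D>g/2\ge4$ and all visits
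are regular. Let $T_j$ be the basin at the start of round $j$. By
Lemma~\ref{l:rounds}, each round contributes at most $1$ to $D$, and only the
last round is incomplete. A complete round $j$ contributes nothing in the
following two cases.
\begin{itemize}
\item If $T_{j+1}\subseteq B_{r_2-1}$, it visits no vertex of norm $r_2$ or
$r_3$, by Lemma~\ref{l:reverse}.
\item If $T_j\supseteq B_{r_3}$, it leaves every such vertex four times, by
Lemma~\ref{l:rounds}.
\end{itemize}
Hence there are complete rounds $j<j'<j''$ to which neither case applies.
Regularity gives $T_{j+1}\supseteq B_{r_1}$ and $T_{j''}\subseteq B_{r_4}$.

Let $u$ count the exits made before round $j''$. It is balanced, and it vanishes
outside $T_{j''}$. Round $j+1$ precedes round $j''$ and leaves every vertex of
$B_{r_1}$ four times, so $u\ge4$ on $B_{r_1}$. By Lemma~\ref{l:fence},
$\min(u,4)$ is an $(r_1,r_4)$-fence.
\end{proof}

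We now combine many annuli.

\begin{lemma}\label{l:many}
Let $t$ be sufficiently large, $s=\lfloor t^{1/4}\rfloor$, and
$K=\lceil(\log t)^{32}\rceil$. For every mechanism, $\UST$ has a $(K,s)$-fence
with probability at least $1-\delta(t)$. The same holds for the uniform spanning
tree of $\Z_N^2$ if $t\le4N^2$.
\end{lemma}

\begin{proof}
Put $n=\lfloor\log s/(6\log K)\rfloor$. For $0\le j<n$, use the radii $r_i$ given
by $\rho=K^{6j}$, so that $R\le s$. Let $H_j$ be the event that
\begin{itemize}
\item neither $A(r_0,r_1)$ nor $A(r_4,r_5)$ is crossed twice, and
\item the reserved arcs in $B_{r_4}\setminus B_{r_1}$, as described by
Lemma~\ref{l:orient}, admit an $(r_1,r_4)$-fence.
\end{itemize}
This event depends only on the undirected edges inside $A(r_0,r_5)$. In the plane
and on the torus alike, it implies that there is a $(K,s)$-fence.

Lemma~\ref{l:one}, Lemma~\ref{l:twice} and (F3) bound the probability of $H_j$ in
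$W_R$ from below. Statement~1 of Lemma~\ref{l:mix} transfers this bound to $\UST$
at a cost of $C/K^2$. The events $H_0,\dots,H_{j-1}$ depend only on edges inside
$B_{\rho/K}$. By Statement~2 of that lemma, the probability of $H_j$ given that
they all fail is thus at least
\[
  c\sqrt{\log K/\log t}-CK^{-1/16}\log t-CK^{-2}.
\]
The subtracted terms are $\mathrm O(1/\log t)$, so this is at least
$c\sqrt{\log K/\log t}$ with a smaller $c$. All $n$ events therefore fail with
probability at most
\[
  \exp\Bigl(-cn\sqrt{\log K/\log t}\Bigr)
  \le\exp\Bigl(-c\sqrt{\log t/\log\log t}\Bigr).
\]
On the torus, Lemma~\ref{l:mix} adds an error of $Cs^2/N^2\le Ct^{-1/2}$, which
is absorbed into $\delta(t)$.
\end{proof}

\subsection{Excursion Lengths.}\label{ss:lengths}

\begin{theorem}\label{t:recurrent}
For every mechanism on $\Z^2$, the walk started from $\UST$ almost surely returns
to $0$ infinitely often. Moreover, $\Prob(\theta_4>t)\le\delta(t)$ for all
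$t\ge16$.
\end{theorem}

\begin{proof}
By adjusting the constants in $\delta$, we may assume that $t$ is large. By
Lemma~\ref{l:fence}, a $(K,s)$-fence forces $\theta_4\le4|B_s|\le36\sqrt t\le t$.
The tail bound follows from Lemma~\ref{l:many}.

Letting $t\to\infty$ in that lemma shows that, almost surely, for every $r$ there
is an $(r,r')$-fence with some $r'$. So we can choose fences $u_1,u_2,\dots$ such
that each equals $4$ on the supports of all earlier ones. The value $4$ is a full
pass through a list, so $u_1+\dots+u_k$ sends exactly the tokens of its summands
and is balanced. By Lemma~\ref{l:fence}, the walk makes at least $4k$ returns,
for every $k$.
\end{proof}

From now on, the \emph{planar walk} is the walk started from $\UST$ with an
independent uniform mechanism.

\begin{theorem}\label{t:main}
Take a uniformly random Eulerian cycle of the bidirected torus $\Z_N^2$. Delete a
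longest excursion from $0$, and let $\gamma_N$ be the remaining closed trail, of
length $S_N$.
\begin{enumerate}
\item For all $N\ge3$ and $t\ge16$, we have
$\Prob(S_N>t)\le C\exp(-c\sqrt{\log t/\log\log t})$.
\item As $N\to\infty$, the trail $\gamma_N$ converges in total variation to the
planar walk stopped at time $\theta_3$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\gamma$ be a closed trail that consists of three excursions from $0$, avoids
$y$, and has length below $2N^2$. If the cycle contains $\gamma$ as a block, then
the fourth excursion is the unique longest one. By Statements~1 and~3 of
Lemma~\ref{l:count},
\begin{equation}\label{eq:transfer}
  \Prob(\gamma_N=\gamma)=M_N(\gamma)
  =\Prob(\text{the walk on }\Z_N^2\text{ begins with }\gamma),
\end{equation}
where the walk uses a uniform element of $\mathcal L$.

For Statement~1, we may assume that $t$ is large and that $t\le4N^2$. Condition
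on the mechanism and apply Lemma~\ref{l:many}. With probability at least
$1-\delta(t)$, the walk completes three excursions inside $B_s$ within
$36\sqrt t<t/2$ steps. They form a trail by Lemma~\ref{l:rounds}.
Summing~\eqref{eq:transfer} over all such trails gives
$\Prob(S_N\le t)\ge1-\delta(t)$.

For Statement~2, fix $\gamma$. By Remark~\ref{r:local}, the right-hand side
of~\eqref{eq:transfer} tends to the probability that the planar walk begins with
$\gamma$. These limits sum to $1$ by Theorem~\ref{t:recurrent}, so the convergence
holds in total variation.
\end{proof}

\begin{corollary}
Let $2k+1\le N$ and $t\ge16$. With probability at least $1-|B_k|\,\delta(t)$, all
arcs with an end in $B_k$ lie in one block of at most $|B_k|(t+2)$ consecutive
arcs of the cycle.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{t:main} at every $v\in B_k$. With the stated probability, the
eight arcs at each such $v$ lie in a block of length at most $t+2$. The blocks of
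adjacent vertices overlap, so the union of all these blocks is again a block.
\end{proof}

Finally, we show that the limit law has a heavy tail.

\begin{theorem}\label{t:heavy}
The planar walk satisfies $\E\sqrt{\theta_3}=\infty$. Consequently,
$\E\sqrt{S_N}\to\infty$.
\end{theorem}

\begin{proof}
Let $\mathcal C$ be the set of closed trails in $\Z^2$, up to translation and
cyclic shift. A class $\gamma\in\mathcal C$ has exactly $|\gamma|$
representatives that start at $0$. It visits at least $|\gamma|/4$ vertices, so
it meets at least $\sqrt{|\gamma|}/2$ rows or at least that many columns. An
extreme visited vertex of a row or column is not exhausted. Hence at least
$\sqrt{|\gamma|}/2$ of the representatives leave $0$ at most three times.

The number $M_N(\gamma)$ depends only on the class of $\gamma$. By
Lemma~\ref{l:count} and Remark~\ref{r:local}, it converges to a limit
$M(\gamma)$, which is the probability that the planar walk begins with any given
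one of those representatives. Therefore
\begin{equation}\label{eq:moment}
  3\,\E\sqrt{\theta_3}\;\ge\;\sum_{j=1}^3\E\sqrt{\theta_j}
  \;\ge\;\frac12\sum_{\gamma\in\mathcal C}|\gamma|\,M(\gamma).
\end{equation}

Now let $\gamma$ be a closed trail from $0$ that leaves $0$ four times. If a round
of the walk on the torus equals $\gamma$, then the lists at the start of that
round are among those counted in Statement~2 of Lemma~\ref{l:count}. By
Lemma~\ref{l:reverse}, they determine the initial lists and the time. So the
expected number of rounds equal to $\gamma$ is at most $M_N(\gamma)$. By
Remark~\ref{r:local} and Fatou's lemma, it is at most $M(\gamma)$ for the planar
walk.

By Theorem~\ref{t:recurrent}, the planar walk completes infinitely many rounds.
The sum of $M(\gamma)$ over these trails is thus infinite, and so is the
right-hand side of~\eqref{eq:moment}. The claim about $S_N$ follows from
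Theorem~\ref{t:main} and Fatou's lemma.
\end{proof}

\section{Conclusion.}

A uniformly random Eulerian cycle of the two-dimensional torus makes one long
excursion from the origin and three short ones, and the short ones have an
explicit limit law. The proof does not follow the cycle step by step. It works
with reserved arcs and iterator values, which certify returns regardless of the
order of traversal.

We have not determined the exact order of the tail. By
Theorems~\ref{t:recurrent} and~\ref{t:heavy}, $\Prob(\theta_3>t)$ decays faster
than every power of $1/\log t$, but it is not $\mathrm O(t^{-1/2-\varepsilon})$
for any $\varepsilon>0$. The main loss in our upper bound is the factor $\log R$
in Lemma~\ref{l:var}. We leave open whether the tail follows a power law.

\end{document}
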